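\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcounter{segno}[section]
\renewcommand{\thesegno}{\thesection.\arabic{segno}}
\newcommand{\seg}{\par\bigskip\refstepcounter{segno}\noindent\textbf{(\thesegno)\ }}
\newenvironment{stmt}[1]{\textbf{#1.}\ \itshape}{\par\smallskip}
\newenvironment{proclaim}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\numberwithin{equation}{segno}
\renewcommand{\labelenumi}{\upshape(\arabic{enumi})}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\FFbar}{\overline{\mathbb{F}}_p}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\mfr}{\mathfrak{m}}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Specialization of $p$-Divisible Groups and Undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}
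\maketitle

\noindent{\scshape Abstract.\ }
In \cite{Wd}, T.~Wedhorn determined the specialization order on
$F$-zips. In particular, specialization between the $p$-kernels of
$p$-divisible groups is governed by a finite combinatorial rule in
which $p$ does not appear.

We show that no such rule exists for $p^2$-kernels or for the
$p$-divisible groups themselves. We construct a $p$-divisible group $Y$
and, for each finite system of equations in non-commuting variables, a
$p$-divisible group $X$, such that $X^n$ specializes to a power of $Y$
exactly when the system has a solution in $n\times n$ matrices over
$\FF_p$. Hence no algorithm decides whether some power of a given
$p$-divisible group specializes to a power of $Y$. As an application we
obtain the same results for the closures of central leaves in the
moduli spaces of principally polarized abelian varieties.

\section*{Introduction}

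Let $k$ be an algebraically closed field of characteristic $p>0$, and
let $X$ and $Y$ be $p$-divisible groups over $k$. For
$1\le\nu\le\infty$ we say that \emph{$X$ specializes to $Y$ at level
$\nu$} if there are a $p$-divisible group $\Gcal$ over a $k$-scheme, a
point $\eta$ of this scheme and a point $s$ in the closure of $\eta$,
such that $\Gcal[p^\nu]$ is geometrically isomorphic to $X[p^\nu]$ at
$\eta$ and to $Y[p^\nu]$ at $s$. For $\nu=\infty$ we just say that $X$
\emph{specializes} to $Y$.

Two coarse versions of this relation are completely understood. Up to
isogeny it is the order on Newton polygons, as conjectured by
Grothendieck and proved by Oort \cite{Oo1}. At level one it is the
twisted Bruhat order found by Wedhorn \cite{Wd}, which gives the
closures of the Ekedahl-Oort strata in the moduli space $\Acal_g$ of
principally polarized abelian varieties. This description was extended
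by Pink, Wedhorn and Ziegler \cite{PWZ} and by Viehmann \cite{Vi}. For
algorithmic results on the singularities of these closures see
Koskivirta and La Porta \cite{KL}.

At higher level the corresponding loci are the level $\nu$ strata of
Vasiu \cite{Va} and the central leaves of Oort \cite{Oo2}, and one
would like to know their closures as well. Earlier results on this
problem, for instance those of Harashita \cite{Ha}, Viehmann \cite{Vi},
and Higuchi and Harashita \cite{HH}, concern minimal $p$-divisible
groups, which are determined by their $p$-kernels. In this paper we
show that the general problem is of a different nature. Our main
result is (see \eqref{main}):

\begin{proclaim}{Theorem}
There is a $p$-divisible group $Y$ of height $184$ over $\FF_p$ with
the following property. To every finite system $\Sigma$ of polynomial
equations with integer coefficients in non-commuting variables one can
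attach explicitly an integer $d\ge1$ and a $p$-divisible group $X$ over
$k$, such that for all $n\ge1$ the following are equivalent:
\begin{enumerate}
\item $X^n$ specializes to $Y^{dn}$.
\item $X^n$ specializes to $Y^{dn}$ at level two.
\item $\S  igma$ has a solution in the matrix ring $M_n(\FF_p)$.
\end{enumerate}
\end{proclaim}

The formulas which define $X$ and $Y$ are the same for all $p$. They
involve one parameter $z\in k$, which may be any element that is
transcendental or of sufficiently large degree over $\FF_p$. The
equation $x^2+1=0$ therefore gives a specialization which exists if and
only if $p\not\equiv3\pmod4$. The relations between $r\times r$ matrix
units give a group $X$ such that $X^n$ specializes to $Y^{dn}$ if and
only if $r$ divides $n$. In particular, specialization cannot be
characterized by inequalities between additive invariants, such as the
Newton polygon, the Hodge polygons of the iterates of Frobenius, or the
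dimensions of schemes of homomorphisms from finite group schemes. From
a theorem of Slobodskoi on finite groups we deduce (see
\eqref{undecidable} and \eqref{leaves}):

\begin{proclaim}{Corollary}
Fix a prime $p$ and let $k=\FFbar$.
\begin{enumerate}
\item No algorithm decides, for a given $p$-divisible group $X$,
whether some power of $X$ specializes to a power of $Y$. The same holds
at each level $\nu\ge2$.
\item There is a principally polarized abelian variety $B_0$ of
dimension $184$ such that no algorithm decides, for a given principally
quasi-polarized $p$-divisible group $Z$, whether the closure of the
central leaf of some power of $Z$ contains a power of $B_0$.
\end{enumerate}
\end{proclaim}

The powers cannot be omitted here. For a fixed pair of groups,
specialization is a question about an orbit closure of an algebraic
group (cf.\ \cite{Va}), and elimination theory decides it. We do not
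describe the closure of an arbitrary leaf. The theorem shows what any
such description would have to contain. We have not tried to make the
number $184$ small.

The proof uses $F$-zips \cite{MW} in a way that differs from
\cite{Wd}. For the groups considered here, the Lie algebra itself
carries a variant of an $F$-zip structure. Dividing by a subgroup
$\alpha_p^r$ marks a subspace of the Lie algebra, and both the zip and
the subspace can be recovered from the $p^2$-kernel of the quotient,
also in families. A degeneration of the zip singles out two subspaces
which are rational over finite fields. The marked subspace forces an
incidence relation between them, while the special fibre does not
remember which two subspaces they were.

The translation of equations into such an incidence relation is a
non-commutative form of the construction by which Reineke \cite{Re}
realizes projective varieties as quiver Grassmannians. Slobodskoi's
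theorem has been used for similar purposes by Bridson and Wilton
\cite{BW} and by K\"uhne and Yashfe \cite{KY}. For the behaviour of
degenerations of modules over an algebra under direct sums, see the
survey of Smal\o\ \cite{Sm}.

Section~1 attaches zips to certain Dieudonn\'e modules. In Section~2 we
define $Y$ and a family of groups $X(c)$ depending on a matrix $c$, and
we state a criterion for $X(c)$ to specialize to a power of $Y$. Its
sufficiency is proved in Section~3 and its necessity in Sections~4
and~5. The last section contains the applications to matrix equations
and to central leaves.

%--------------------------------------------------------------------

\section{Dieudonn\'e modules and zips}

\seg\label{dieudonne}
Let $R$ be a perfect field or a perfect valuation ring of
characteristic $p$. We write $\sigma$ for the Frobenius of $R$ and of
$W(R)$, and $[x]$ for the Teichm\"uller lift of $x\in R$. A
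\emph{Dieudonn\'e module} over $R$ is a finite free $W(R)$-module $M$
with a $\sigma$-linear operator $F$ and a $\sigma^{-1}$-linear operator
$V$ such that $FV=VF=p$. The $R$-module $M/VM$ is then finite free.
Covariant Dieudonn\'e theory is an equivalence between $p$-divisible
groups over $R$ and Dieudonn\'e modules over $R$, compatible with base
change (\cite{Be}; see also \cite{La}, Theorem~6.4). The module
$M/p^\nu M$ with its operators depends only on the $p^\nu$-kernel.

For an integer $j$ we put
\[
\Phi_j=pV^{-j}.
\]
This is a $\sigma^j$-linear automorphism of $M[1/p]$ which commutes
with $V$.

\seg\label{zip}
A \emph{zip} over $R$ is a finite free $R$-module $E$ with a finite
descending filtration $C^\bullet$ and a finite ascending filtration
$D_\bullet$, both by direct summands, and with $\sigma^j$-linear
bijections
\[
\varphi_j\colon C^j/C^{j+1}\longrightarrow D_j/D_{j-1}.
\]
This differs from the notion of an $F$-zip in \cite{MW} only in that
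the power of Frobenius depends on $j$. A \emph{marked zip} is a zip
together with a direct summand $H\subset E$.

\seg\label{standard}
Let $a_1,\dots,a_r\ge2$ be integers and let $g\in\GL_r(W(R))$. Let $N$
be the free $W(R)$-module with basis $V^le_i$, for $1\le i\le r$ and
$0\le l<a_i$, on which $V$ acts as the notation suggests and by
\[
V^{a_i}e_i=pf_i,\qquad f_i=\sum_{i'}g_{i'i}e_{i'}.
\]
Then
\begin{equation}\label{bounds}
V^{\max a_i}N\subset pN\subset V^{\min a_i}N.
\end{equation}
So $N$ is a Dieudonn\'e module with $F=pV^{-1}$. We call the family
$(a_i)$ its \emph{type}. Both the $e_i$ and the $f_i$ give a basis of
$E=N/VN$.

Suppose that $R$ is a field. Each $x\in N$ has a unique $V$-adic
expansion in terms of the $f_i$, and also one in terms of the $e_i$.
We have
\[
x=\sum_{i}\sum_{l\ge0}V^l[x_{il}]f_i
\quad\Longrightarrow\quad
\Phi_jx=\sum_{i}\sum_{l\ge0}V^{l+a_i-j}[x_{il}^{p^{a_i}}]e_i .
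\]
Hence $N\cap\Phi_j^{-1}N$ and $N\cap\Phi_jN$ have the colengths
\begin{equation}\label{colength}
\sum_i\max(j-a_i,0)\qquad\text{and}\qquad\sum_i\max(a_i-j,0)
\end{equation}
in $N$. Their images in $E$ are
\[
C^j=\langle f_i\mid a_i\ge j\rangle
\qquad\text{and}\qquad
D_j=\langle e_i\mid a_i\le j\rangle ,
\]
and $\Phi_j$ induces the $\sigma^j$-linear bijection
$\varphi_j\colon C^j/C^{j+1}\to D_j/D_{j-1}$ which sends $f_i$ to $e_i$
whenever $a_i=j$. Thus $E$ is a zip, and this structure depends only on
the Dieudonn\'e module $N$.

\seg\label{basic}
We need two special cases. The module $S_a$ has type $(a)$ and one
generator $e$, with
\[
V^ae=pe.
\]
The ring $W(\FF_{p^a})$ acts on $S_a$ by $e\mapsto we$. Hence every
element of $\GL_r(\FF_{p^a})$, acting on $S_a^r/VS_a^r$, is induced by
an automorphism of $S_a^r$, provided that $R$ contains $\FF_{p^a}$.

For $t\in R$ the module $P_a(t)$ has type $(a,a+1)$ and two generators
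$e,e'$, with
\[
V^ae=pe',\qquad V^{a+1}e'=p(e+[t]e').
\]
We write $P_a=P_a(0)$. The zip of $P_a$ is given by
\begin{equation}\label{zipP}
D_a=C^{a+1}=\langle e\rangle,\qquad
\varphi_a(e')=e,\qquad\varphi_{a+1}(e)=e'.
\end{equation}

\seg\label{split}
\begin{stmt}{Lemma}
Let $K$ be an algebraically closed field, $t\in K^\times$ and $q=p^a$.
Let $\lambda,\mu\in K$ satisfy
\[
\lambda^{q-1}=-t^{-q},\qquad\mu^{pq-1}=t.
\]
Then there is an isomorphism $S_a\oplus S_{a+1}\to P_a(t)$ which,
modulo $V$, sends the two generators to $\lambda e$ and to
$\mu(e+te')$.
\end{stmt}

\begin{proof}
The operator $\Phi_a$ preserves $N=P_a(t)$. On $N/VN$ it sends $e'$ to
$e$ and kills $e+te'$, so it sends $e$ to $-t^qe$. Let $N=N'\oplus N''$
be the decomposition in which $\Phi_a$ is bijective on $N'$ and
topologically nilpotent on $N''$. It is stable under $F$ and $V$, and
\[
N'/VN'=Ke,\qquad N''/VN''=K(e+te').
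\]
Since $pN'=V^aN'$, the rank of $N'$ is $a$, and so the rank of $N''$ is
$a+1$. As $V$ is nilpotent on $N''/pN''$ with one-dimensional cokernel,
we get $V^{a+1}N''=pN''$. Thus $\Phi_{a+1}$ is bijective on $N''$.
Modulo $V$ it sends $e+te'$ to $t^{-1}(e+te')$, because
$\varphi_{a+1}(e+te')$ is the class of $e'$ modulo $e$.

It follows that $\lambda e$ is fixed by $\Phi_a$ and $\mu(e+te')$ is
fixed by $\Phi_{a+1}$, modulo $V$. By Lang's theorem, $\Phi_a-1$ is
surjective on $VN'$ and $\Phi_{a+1}-1$ is surjective on $VN''$. Hence
the two vectors lift to fixed vectors of $N'$ and $N''$. These define
isomorphisms $S_a\to N'$ and $S_{a+1}\to N''$.
\end{proof}

\seg\label{glue}
Let $N$ be as in \eqref{standard} and let $H\subset N/VN$ be a direct
summand. We set
\[
N[H]=\{\,x\in V^{-1}N\mid Vx\bmod VN\in H\,\}.
\]
Then $N\subset N[H]\subset V^{-1}N$. Both $F$ and $V$ map $V^{-1}N$
into $N$, by \eqref{bounds}, and $V^{-1}N/N[H]$ is a finite free
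$R$-module. Therefore $N[H]$ is a Dieudonn\'e module, and its formation
commutes with base change.

%--------------------------------------------------------------------

\section{The groups $X(c)$ and $Y$}

\seg\label{defY}
Over $\FF_p$ we define
\[
N_Y=(S_{13}\oplus P_{13})\oplus(P_{15}\oplus P_{16})\oplus S_{19}
\oplus(S_{20}\oplus P_{20}).
\]
We refer to the four displayed summands as the \emph{blocks}. In
$N_Y/VN_Y$ let $h$ be the sum of the generators of $S_{13}$, $S_{19}$
and $S_{20}$, and let $h'$ be the sum of the generators $e$ of $P_{13}$
and $P_{20}$. Put $H_Y=\langle h,h'\rangle$. We denote by $Y$ the
$p$-divisible group with Dieudonn\'e module $N_Y[H_Y]$. It has height
$184$ and dimension $11$.

\seg\label{defX}
A \emph{datum of size $d$} consists of two $\FF_p$-vector spaces $A$
and $B$ of dimension $2d$, a surjective linear map
$\pi\colon A\to\FF_p^d$, and a $k$-linear map
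\[
c\colon A\otimes k\longrightarrow B\otimes k.
\]
We denote the datum simply by $c$. Choose bases of $A$ and $B$, and
define over $k$
\[
N_X=(S_{13}^{2d}\oplus S_{14}^d)\oplus
(S_{15}^d\oplus S_{16}^{2d}\oplus S_{17}^d)\oplus S_{19}^d\oplus
(S_{20}^{2d}\oplus S_{21}^d),
\]
again with four blocks. Each block has the same type as the
corresponding block of $N_Y^d$. Let $E_j\subset N_X/VN_X$ be the
summand which comes from the copies of $S_j$. The bases identify
\[
E_{13}=A\otimes k,\qquad E_{16}=B\otimes k,\qquad E_{19}=k^d,\qquad
E_{20}=A\otimes k.
\]
In the zip of $N_X$ we have $C^j=\bigoplus_{i\ge j}E_i$ and
$D_j=\bigoplus_{i\le j}E_i$, and $\varphi_j$ is given by $\sigma^j$ on
the coordinates of $E_j$. We put
\[
H_c=\{\,(y,c(y),\pi(y),y)\mid y\in A\otimes k\,\}
\subset E_{13}\oplus E_{16}\oplus E_{19}\oplus E_{20},
\]
and we denote by $X(c)$ the $p$-divisible group with Dieudonn\'e module
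$N_X[H_c]$. For the direct sum $c^{\oplus n}$ of $n$ copies of the
datum we have $X(c^{\oplus n})\cong X(c)^n$.

\seg\label{criterion}
An \emph{admissible pair} for a datum of size $d$ consists of an
$\FF_p$-subspace $U\subset A$ and an $\FF_{p^{16}}$-subspace
$U'\subset B\otimes\FF_{p^{16}}$, both of dimension $d$, such that
\[
\pi\colon U\to\FF_p^d\ \text{ is bijective}\qquad\text{and}\qquad
c(U)\subset U'\otimes_{\FF_{p^{16}}}k.
\]
The next three sections prove the following criterion.

\begin{proclaim}{Theorem}
For a datum $c$ of size $d$ the following are equivalent:
\begin{enumerate}
\item $X(c)$ specializes to $Y^d$.
\item $X(c)$ specializes to $Y^d$ at level two.
\item There is an admissible pair for $c$.
\end{enumerate}
\end{proclaim}

The implication from (1) to (2) holds by definition.

%--------------------------------------------------------------------

\section{Construction of specializations}

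\seg\label{sufficient}
Let $K$ be an algebraic closure of $k(\!(t)\!)$. Let $R\subset K$ be
the integral closure of $k[\![t]\!]$, and let $\mfr$ be its maximal
ideal. This is a perfect valuation ring with residue field $k$.

\begin{proclaim}{Proposition}
If $c$ has an admissible pair, then there is a $p$-divisible group over
$R$ with generic fibre $X(c)_K$ and special fibre $Y^d$.
\end{proclaim}

\begin{proof}
Let $(U,U')$ be an admissible pair. Let $u_1,\dots,u_d$ be the basis of
$U$ which $\pi$ maps to the standard basis of $\FF_p^d$, and complete
it by $w_1,\dots,w_d$ to a basis of $A$. Choose a basis
$u'_1,\dots,u'_d$ of $U'$ and complete it by $w'_1,\dots,w'_d$ to a
basis of $B\otimes\FF_{p^{16}}$. We will choose non-zero elements
$t_{13},t_{20}\in\mfr$ and consider the Dieudonn\'e module
\[
\Ncal=\bigl(S_{13}\oplus P_{13}(t_{13})\bigr)^d\oplus
\bigl(P_{15}(t)\oplus P_{16}(t)\bigr)^d\oplus S_{19}^d\oplus
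\bigl(S_{20}\oplus P_{20}(t_{20})\bigr)^d
\]
over $R$. Its special fibre is $N_Y^d$. Put $E=\Ncal/V\Ncal$. We
identify the generic fibre of $\Ncal$ with $N_X\otimes W(K)$ block by
block, using \eqref{split} and the automorphisms from \eqref{basic}.

In the second block we let $u'_i$ correspond to the vector $\mu(e+te')$
in the $i$-th copy of $P_{15}(t)$, and $w'_i$ to the vector $\lambda e$
in the $i$-th copy of $P_{16}(t)$. Since $\mu\in\mfr$, we have
\begin{equation}\label{small1}
U'\otimes k\subset\mfr E.
\end{equation}
Next we choose a non-zero $\varepsilon\in\mfr$ so small that
\begin{equation}\label{small2}
\varepsilon\cdot(B\otimes k)\subset\mfr E.
\end{equation}
This condition involves only the second block.

For $a=13$ and $a=20$ we define $t_a\in\mfr$ by
$t_a^{q}=-\varepsilon^{q-1}$, where $q=p^a$. Then \eqref{split} applies
to $P_a(t_a)$ with $\lambda=\varepsilon^{-1}$. In the first and in the
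fourth block we let $u_i$ correspond to the generator of the $i$-th
copy of $S_a$, and $w_i$ to the vector $\varepsilon^{-1}e$ in the
$i$-th copy of $P_a(t_a)$. In the third block we take the identity.

The subspace $H_c\otimes K$ of $E\otimes K$ has the basis
\[
\bigl(u_i,\ c(u_i),\ \pi(u_i),\ u_i\bigr),\qquad
\bigl(\varepsilon w_i,\ \varepsilon c(w_i),\ \varepsilon\pi(w_i),\
\varepsilon w_i\bigr)\qquad(1\le i\le d).
\]
By \eqref{small1} and \eqref{small2} these vectors lie in $E$, and
modulo $\mfr$ they are the vectors $h$ and $h'$ in the $i$-th copy of
$N_Y/VN_Y$. So they span a direct summand $H\subset E$ with generic
fibre $H_c\otimes K$ and special fibre $H_Y^d$. The group with
Dieudonn\'e module $\Ncal[H]$ has the required fibres.
\end{proof}

%--------------------------------------------------------------------

\section{The marked zip of a family}

\seg\label{setting}
In this section and the next we assume that $X(c)$ specializes to $Y^d$
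at level two. After a base change, the family is given by a Dieudonn\'e
module $\Mcal$ over a valuation ring $R\supset k$ with algebraically
closed fraction field $K$, and $\eta$ and $s$ are the generic point and
the closed point. The ring $R$ is perfect and henselian. Its maximal
ideal is denoted by $\mfr$, and its residue field $\kappa$ is
algebraically closed.

We will use the following standard fact repeatedly. If a semilinear map
of finite free $R$-modules has the same rank over $K$ and over
$\kappa$, then its kernel and its image are direct summands, and their
formation commutes with base change to $K$ and to $\kappa$.

\seg\label{recover}
\begin{stmt}{Lemma}
Let $(N,H)$ be the base change of $(N_X,H_c)$ or of $(N_Y^d,H_Y^d)$ to
a perfect field, and let $M=N[H]$. Then $pM\subset V^{12}M$, and with
$\Phi=\Phi_{18}$ we have
\[
M\cap\Phi M=N\cap\Phi N,\qquad M\cap\Phi^{-1}M=N\cap\Phi^{-1}N.
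\]
The sum of these two lattices is $N$.
\end{stmt}

\begin{proof}
By \eqref{bounds} we have $pM\subset V^{-1}pN\subset V^{12}N\subset
V^{12}M$.

Write $N=N'\oplus N''$, where $N'$ is the sum of the first two blocks
and $N''$ is the sum of the last two. Again by \eqref{bounds},
\[
\Phi^{-1}N'\subset VN',\qquad\Phi N''\subset VN''.
\]
In both cases $H$ projects injectively to the first block and to the
fourth block. So if one of the two components of an element
$(x',x'')\in M\subset V^{-1}N'\oplus V^{-1}N''$ lies in $N$, then both
do.

Suppose that $x=(x',x'')$ and $\Phi x$ lie in $M$. Then
$x'\in\Phi^{-1}V^{-1}N'\subset N'$ and
$\Phi x''\in\Phi V^{-1}N''\subset N''$. Hence $x$ and $\Phi x$ lie in
$N$, which proves both equalities. Finally, $N\cap\Phi N$ contains $N'$
and $N\cap\Phi^{-1}N$ contains $N''$.
\end{proof}

\seg\label{truncate}
Let $M$ be a Dieudonn\'e module with $pM\subset V^{12}M$. Then
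$\tau=\Phi_{12}$ preserves $M$. We denote by $T(M)$ the module
$M/V^{12}M$, which is killed by $p$, together with the two commuting
semilinear operators $V$ and $\tau$.

\begin{proclaim}{Lemma}
We have $p\Mcal\subset V^{12}\Mcal$. The $R$-module $T(\Mcal)$ is
finite free, and its fibres over $K$ and $\kappa$ are isomorphic, with
their operators, to the base changes of $T(N_X[H_c])$ and
$T(N_Y[H_Y]^d)$.
\end{proclaim}

\begin{proof}
Let $M$ and $M'$ be Dieudonn\'e modules over a perfect field such that
$pM\subset V^{12}M$ and $M'/p^2M'\cong M/p^2M$. Then
$pM'\subset V^{12}M'+p^2M'$, so $pM'\subset V^{12}M'$ by Nakayama's
lemma. It follows that $p^2M'\subset V^{24}M'$, and similarly for $M$.
We obtain an isomorphism $M'/V^{24}M'\cong M/V^{24}M$ compatible with
$V$. The operator $\tau$ on $T(M)$ is the composite of
\[
p\colon M/V^{12}M\longrightarrow V^{12}M/V^{24}M
\]
with the inverse of the bijection induced by $V^{12}$ between the same
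modules. Hence $T(M')\cong T(M)$. By \eqref{recover} this applies to
both fibres of $\Mcal$.

The module $\Mcal/V^{12}\Mcal$ is a successive extension of Frobenius
twists of the finite free $R$-module $\Mcal/V\Mcal$. So it injects into
the corresponding module over $K$, which is killed by $p$. It is
therefore an $R$-module, and it is finite free.
\end{proof}

\seg\label{familyzip}
\begin{stmt}{Proposition}
There is a marked zip $(E,H)$ over $R$ whose fibre over $K$ is the base
change of $(N_X/VN_X,H_c)$ and whose fibre over $\kappa$ is the base
change of $(N_Y/VN_Y,H_Y)^d$.
\end{stmt}

\begin{proof}
Let $M=N[H]$ be either of the two modules in \eqref{recover}. Consider
the following lattices in $M$:
\begin{enumerate}
\item $VM$, $V^6M$ and $\tau M$;
\item $M\cap\Phi_{18}^{-1}M=\{x\in M\mid\tau x\in V^6M\}$ and
$M\cap\Phi_{18}M=\{x\in M\mid V^6x\in\tau M\}$;
\item their sum $N$, and then $\tau N$ and $V^iN$ for $1\le i\le10$;
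\item for $12\le j\le22$ the lattices
\begin{align*}
\hat C^j&=N\cap\Phi_j^{-1}N=\{x\in N\mid\tau x\in V^{j-12}N\},\\
\hat D_j&=N\cap\Phi_jN=\{x\in N\mid V^{j-12}x\in\tau N\};
\end{align*}
\item $\hat C^j+VN$ and $\hat D_j+VN$.
\end{enumerate}
All of them contain $V^{12}M$, because
$V^{11}M\subset V^{10}N\subset\tau N$ by \eqref{bounds}. So they
correspond to subspaces of $T(M)$. Each of these subspaces is the
kernel or the image of a semilinear map built from $V$, $\tau$ and the
preceding ones. By \eqref{standard} and \eqref{recover}, its
codimension depends only on the type of $N$ and on the dimension of
$H$. These are the same for the two choices of $M$.

We now perform the same constructions in $T=T(\Mcal)$. By
\eqref{truncate} and \eqref{setting}, each step gives a direct summand
of $T$ with the expected fibres. We denote those from (3) and (4) by
$\mathbf N$, $\hat{\mathbf C}^j$ and $\hat{\mathbf D}_j$. Put
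\[
E=\mathbf N/V\mathbf N,\qquad H=VT/V\mathbf N,
\]
and let $C^j$ and $D_j$ be the images of $\hat{\mathbf C}^j$ and
$\hat{\mathbf D}_j$ in $E$. The necessary inclusions between these
summands hold over $K$, hence over $R$.

It remains to define $\varphi_j$ for $13\le j\le21$. For
$x\in\hat{\mathbf C}^j$ choose $y\in\mathbf N$ with
$V^{j-12}y=\tau x$. Then $y\in\hat{\mathbf D}_j$. In either fibre, lifts
of $x$ and $y$ to $M$ satisfy
\[
y-\Phi_jx\in V^{24-j}M\subset VN.
\]
Thus over $K$ the class of $y$ in $D_j/D_{j-1}$ depends only on the
class of $x$ in $C^j/C^{j+1}$. The same holds over $R$, since
$D_j/D_{j-1}$ is torsion free. We obtain a $\sigma^j$-linear map
$\varphi_j$ which induces the map of \eqref{standard} in both fibres.
It is bijective because it is bijective over $\kappa$.
\end{proof}

%--------------------------------------------------------------------

\section{The specialization criterion}

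\seg\label{norm}
We keep the assumptions of \eqref{setting} and the marked zip $(E,H)$
of \eqref{familyzip}. A \emph{lattice} in a $K$-vector space is the
$R$-span of a basis. We let $\sigma$ act on $K^r$ coordinatewise.

\begin{proclaim}{Lemma}
Let $L\subset K^r$ be a lattice and let $a\ge1$. If $\sigma^aL\subset
L$, then $L\subset R^r$. If $\sigma^aL\subset\mfr L$, then
$L\subset\mfr R^r$, and in particular $L\cap k^r=0$.
\end{proclaim}

\begin{proof}
Write the valuation multiplicatively. Let $\rho$ be the largest value
of a coordinate of a vector of $L$. It is attained on a basis. The two
hypotheses give $\rho^{p^a}\le\rho$ and $\rho^{p^a}<\rho$,
respectively.
\end{proof}

\seg\label{blocks}
For $j=14,17,19$ we have $E=D_j\oplus C^{j+1}$, because this holds over
$\kappa$. Hence
\begin{equation}\label{blocksum}
E=D_{14}\oplus(C^{15}\cap D_{17})\oplus(C^{18}\cap D_{19})\oplus C^{20},
\end{equation}
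and this induces the decomposition into blocks in both fibres. There is
a lattice $L\subset A\otimes K$ such that
\[
H=\{\,(y,c(y),\pi(y),y)\mid y\in L\,\}.
\]
By \eqref{blocksum}, each of the four components of an element of $H$
lies in $E$.

\seg\label{source}
\begin{stmt}{Lemma}
The $\FF_p$-vector space $U=L\cap A$ has dimension $d$, and
$\pi\colon U\to\FF_p^d$ is bijective.
\end{stmt}

\begin{proof}
The first and the fourth projection map $H$ into the direct summands
$D_{13}$ and $C^{20}\cap D_{20}$ of $E$, as one sees over $K$. Both
maps are bijective over $\kappa$ by the definition of $H_Y$, hence they
are bijective. Thus both summands are equal to $L$ as lattices in
$A\otimes K$.

Consider the composites
\begin{gather*}
D_{13}\longrightarrow C^{13}/C^{14}
\xrightarrow{\ \varphi_{13}\ }D_{13},\\
C^{20}\cap D_{20}\longrightarrow C^{20}/C^{21}
\xrightarrow{\ \varphi_{20}\ }D_{20}/D_{19}\cong C^{20}\cap D_{20}.
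\end{gather*}
Over $K$ they are $\sigma^{13}$ and $\sigma^{20}$. So $L$ is stable
under both operators. Every vector of $A\otimes\FFbar$ has a finite
orbit under $\sigma$, and $13$ and $20$ are coprime. Hence the
$\FFbar$-vector space $L\cap(A\otimes\FFbar)$ is stable under $\sigma$,
and so it equals $U\otimes\FFbar$. In particular, the vectors of $L$
which are fixed by $\sigma^{13}$ form the space
$U\otimes\FF_{p^{13}}$.

Reduction modulo $\mfr$ maps this space bijectively onto the space of
fixed vectors in $L/\mfr L$. It is injective by \eqref{norm}. It is
surjective by Hensel's lemma, since the Jacobian matrix of the equation
$y-\sigma^{13}y=0$, written in a basis of $L$, is the identity.

Now $L/\mfr L=H_Y^d\otimes\kappa$. By \eqref{zipP}, the reduction of
$\sigma^{13}$ fixes the $d$ vectors $h$ and kills the $d$ vectors $h'$.
Its fixed vectors are therefore the $\FF_{p^{13}}$-linear combinations
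of the vectors $h$. This shows that $\dim U=d$. A non-zero combination
of the vectors $h$ has a non-zero component in the third block. Hence
$\pi(u)\ne0$ for all non-zero $u\in U$.
\end{proof}

\seg\label{target}
\begin{stmt}{Lemma}
There is an $\FF_{p^{16}}$-subspace $U'\subset B\otimes\FF_{p^{16}}$ of
dimension $d$ such that $E\cap(B\otimes k)\subset U'\otimes k$.
\end{stmt}

\begin{proof}
By \eqref{zipP} we have $C^{16}+D_{16}=E$ over $\kappa$, hence over
$R$. So the formation of the direct summand
$\Lambda=C^{16}\cap D_{16}$ commutes with base change. Its generic
fibre is $B\otimes K$, so that $\Lambda=E\cap(B\otimes K)$. Put
$\Lambda'=D_{16}/D_{15}$. Let $\beta\colon\Lambda\to\Lambda'$ be the
projection, and let $\psi$ be the composite
\[
\Lambda\longrightarrow C^{16}/C^{17}
\xrightarrow{\ \varphi_{16}\ }\Lambda'.
\]
Over $K$ the map $\beta$ is bijective and $\beta^{-1}\psi=\sigma^{16}$.

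The special fibre of $\Lambda$ has a basis consisting of the vectors
$e$ in the $d$ copies of $P_{15}$ and in the $d$ copies of $P_{16}$. By
\eqref{zipP},
\begin{align*}
\beta(e)&=0,&\psi(e)&=e'&&\text{in }P_{15},\\
\beta(e)&=e,&\psi(e)&=0&&\text{in }P_{16}.
\end{align*}
Lift this basis to $\Lambda$. The images of the first $d$ vectors under
$\psi$ and of the last $d$ vectors under $\beta$ form a basis of
$\Lambda'$. For $x_1,x_2\in R^d$ we have, in these bases,
\[
\beta(x_1,x_2)=(b_1x_1,\ b_2x_1+x_2),\qquad
\psi(x_1,x_2)=(x_1^{(q)}+a_1x_2^{(q)},\ a_2x_2^{(q)}).
\]
Here $q=p^{16}$, the exponent $(q)$ means that all entries are raised
to the $q$-th power, and $a_1,a_2,b_1,b_2$ are $d\times d$ matrices
with entries in $\mfr$.

Let $Z$ be a $d\times d$ matrix with entries in $\mfr$, and let
$\Gamma=\{(x,Zx)\}\subset\Lambda$ be its graph. Then $\psi(\Gamma)$ is
the graph of $a_2Z^{(q)}(1+a_1Z^{(q)})^{-1}$. Hence
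$\beta(\Gamma)\subset\psi(\Gamma)$ if and only if
\[
Z+b_2-a_2Z^{(q)}(1+a_1Z^{(q)})^{-1}b_1=0.
\]
Modulo $\mfr$ this equation has the solution $Z=0$, and its Jacobian
matrix is the identity. By Hensel's lemma it has a solution, which we
fix. Then $\Gamma\otimes K$ is stable under $\sigma^{16}$. So it is of
the form $U'\otimes K$ for an $\FF_q$-subspace $U'\subset
B\otimes\FF_q$ of dimension $d$.

The maps $\beta$ and $\psi$ induce maps
$\Lambda/\Gamma\to\Lambda'/\psi(\Gamma)$. Modulo $\mfr$ the first is
bijective and the second is zero. Therefore
\[
\sigma^{16}(\Lambda/\Gamma)\subset\mfr\cdot(\Lambda/\Gamma).
\]
Apply \eqref{norm} in an $\FF_q$-basis of $(B\otimes\FF_q)/U'$. It
shows that every vector of $\Lambda\cap(B\otimes k)$ has image zero in
$\Lambda/\Gamma$.
\end{proof}

\seg\emph{Proof of Theorem~\eqref{criterion}.}\
We have seen in \eqref{sufficient} that (3) implies (1). Assume (2),
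and take $U$ and $U'$ from \eqref{source} and \eqref{target}. For
$u\in U\subset L$, the vector $c(u)$ lies in $B\otimes k$, and it lies
in $E$ by \eqref{blocks}. Hence $c(u)\in U'\otimes k$, and $(U,U')$ is
an admissible pair.\hfill$\square$

%--------------------------------------------------------------------

\section{Applications to matrix equations and central leaves}

\seg\label{datum}
Let $\Sigma$ be a finite system of polynomial equations with integer
coefficients in non-commuting variables $x_1,\dots,x_m$. By introducing
new variables for products we may assume that all equations have degree
at most two. This does not affect solvability in any ring. With $x_0=1$
we write the equations as
\[
\sum_{i,j=0}^m\gamma_{lij}\,x_ix_j=0\qquad(1\le l\le s),
\]
and we include among them the equations $x_0x_j-x_jx_0=0$.

Choose $d$ such that $d+1\ge(m+1)^2$ and $d+1\ge m+1+s$. We write the
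elements of $A=\FF_p^{2d}$ and of $B=\FF_p^{2d}$ as
\[
\bigl((y_{ij})_{0\le i,j\le m},\ *,\ v\bigr)\qquad\text{and}\qquad
\bigl((y_i)_{0\le i\le m},\ (y'_l)_{1\le l\le s},\ *,\ v\bigr),
\]
where $v\in\FF_p^{d-1}$ and $*$ stands for the remaining coordinates.
For $y=((y_{ij}),*,v)\in A$ we put $\pi(y)=(y_{00},v)$ and
\begin{align*}
c_j(y)&=\bigl((y_{ij})_i,\ 0,\ 0,\ 0\bigr)\qquad(0\le j\le m),\\
c_{m+1}(y)&=\Bigl(0,\ \bigl(\textstyle\sum_{i,j}\gamma_{lij}y_{ij}\bigr)_l,\
0,\ 0\Bigr),\\
c_{m+2}(y)&=(0,\ 0,\ 0,\ v).
\end{align*}
Finally we choose $z\in k$ such that $1,z,\dots,z^{m+2}$ are linearly
independent over $\FF_{p^{16}}$, and we set
\[
c_\Sigma=\sum_{j=0}^{m+2}z^jc_j.
\]
This defines a datum of size $d$.

\seg\label{linearize}
\begin{stmt}{Lemma}
The datum $c_\Sigma^{\oplus n}$ has an admissible pair if and only if
$\Sigma$ has a solution in $M_n(\FF_p)$.
\end{stmt}

\begin{proof}
In $c_\Sigma^{\oplus n}$ each of the coordinates above takes values in
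$\FF_p^n$. By the choice of $z$, the condition
$c_\Sigma(U)\subset U'\otimes k$ means that $c_j(U)\subset U'$ for all
$j$.

Let $\xi_1,\dots,\xi_m$ be a solution, and put $\xi_0=1$. Let $U$
consist of the vectors $((\xi_i\xi_jw),0,v)$, and let $U'$ be spanned
by the vectors $((\xi_iw),0,0,v)$, where $w\in\FF_p^n$ and
$v\in\FF_p^{n(d-1)}$. This pair is admissible.

Conversely, let $(U,U')$ be admissible. For $w\in\FF_p^n$ let $u(w)$ be
the element of $U$ with $\pi(u(w))=(w,0)$. Its coordinates are
$y_{ij}=\eta_{ij}w$ for certain matrices $\eta_{ij}\in M_n(\FF_p)$,
with $\eta_{00}=1$. The vectors $c_0(u(w))$ together with $c_{m+2}(U)$
span a space of dimension $nd$, so they span $U'$. Hence an element of
$U'$ with $v=0$ and $y_0=w\in\FF_p^n$ is equal to $c_0(u(w))$. We apply
this to $c_j(u(w))$ for $j\le m$ and to $c_{m+1}(u(w))$, and we obtain
\[
\eta_{ij}=\eta_{i0}\eta_{0j},\qquad
\sum_{i,j}\gamma_{lij}\eta_{ij}=0.
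\]
The second set of equations includes $\eta_{0j}=\eta_{j0}$. Therefore
the matrices $\xi_j=\eta_{0j}$ solve $\Sigma$.
\end{proof}

\seg\label{main}
Put $X_\Sigma=X(c_\Sigma)$. Since $X_\Sigma^n\cong
X(c_\Sigma^{\oplus n})$, we obtain from \eqref{criterion} and
\eqref{linearize}:

\begin{proclaim}{Theorem}
Let $n\ge1$ and $2\le\nu\le\infty$. Then $X_\Sigma^n$ specializes to
$Y^{dn}$ at level $\nu$ if and only if $\Sigma$ has a solution in
$M_n(\FF_p)$.
\end{proclaim}

\seg\label{undecidable}
Now fix $p$ and let $k=\FFbar$. As input to an algorithm, a
$p$-divisible group is given by the matrix of $V$ in a basis of its
Dieudonn\'e module, with entries in the ring generated by the
Teichm\"uller lifts of a finite field. Such a matrix for $X_\Sigma$ can
be computed from $\Sigma$.

We use the following theorem of Slobodskoi (\cite{Sl}; see \cite{BW},
Section~2): there is a finitely presented group $G$ for which no
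algorithm decides whether a given word in the generators has trivial
image in every finite quotient of $G$.

\begin{proclaim}{Corollary}
Let $2\le\nu\le\infty$. No algorithm decides, for a given $p$-divisible
group $X$, whether some positive power of $X$ specializes to a power of
$Y$ at level $\nu$. This remains true if $X$ is required to be one of
the groups $X_\Sigma$.
\end{proclaim}

\begin{proof}
Let $w$ be a word in the generators of $G$. We take variables for the
generators and their inverses, and four more variables
$r_1,r_2,s_1,s_2$. Let $\Sigma_w$ consist of the equations which define
the inverses, the relations of $G$, and the equation
\[
r_1(w-1)s_1+r_2(w-1)s_2=1.
\]
A solution in $M_n(\FF_p)$ with $n\ge1$ gives a homomorphism
$G\to\GL_n(\FF_p)$ under which $w$ is non-trivial.

Conversely, suppose that $w$ is non-trivial in a finite quotient of
order $n$. In the regular representation of this quotient over $\FF_p$,
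the matrix $w-1$ has rank at least $n/2$. The identity is a sum of two
matrices of rank at most $\lceil n/2\rceil$, and each of them has the
form $r(w-1)s$. So $\Sigma_w$ has a solution in $M_n(\FF_p)$.

By comparing heights, the only power of $Y$ to which $X_\Sigma^n$ can
specialize is $Y^{dn}$. The assertion now follows from \eqref{main} and
Slobodskoi's theorem.
\end{proof}

In particular, the least $n$ for which $X^n$ specializes to a power of
$Y$, if there is one, is not bounded by any computable function of the
height of $X$.

\seg\label{leaves}
For a $p$-divisible group $X$ of height $g$ over $k$ we endow
$X\times X^t$ with its standard principal quasi-polarization, where
$X^t$ is the Serre dual. Let $\Ccal(X)\subset\Acal_g$ be the
corresponding central leaf. It consists of the points whose
quasi-polarized $p$-divisible group is geometrically isomorphic to
$X\times X^t$, and it is locally closed \cite{Oo2}. It is not empty.
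Indeed, every symmetric Newton polygon occurs in $\Acal_g$ \cite{Oo1},
and a quasi-polarized isocrystal over $k$ is determined by its Newton
polygon, so a quasi-isogeny produces a point of $\Ccal(X)$.

Fix a principally polarized abelian variety $B_0$ in $\Ccal(Y)$. It has
dimension $184$. Together with \eqref{undecidable}, the next result
proves the second part of the corollary in the introduction.

\begin{proclaim}{Corollary}
For every system $\Sigma$ and every $n\ge1$ the following are
equivalent:
\begin{enumerate}
\item $B_0^{dn}$ lies in the closure of $\Ccal(X_\Sigma^n)$ in
$\Acal_{184dn}$.
\item $\Sigma$ has a solution in $M_n(\FF_p)$.
\end{enumerate}
\end{proclaim}

\begin{proof}
Write $X=X_\Sigma^n$ and $g=184dn$. Assume (2), and let $\Gcal$ be the
$p$-divisible group constructed in \eqref{sufficient}. Choose $\nu$
such that a $p$-divisible group of height $g$ over an algebraically
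closed field is determined by its $p^\nu$-kernel (\cite{Oo2},
Corollary~1.7). The truncation $\Gcal[p^\nu]$ descends to a finite
extension $k[\![u]\!]$ of $k[\![t]\!]$, where it is a deformation of
$Y^{dn}[p^\nu]$. Every such deformation is the $p^\nu$-kernel of a
deformation $\Gcal'$ of $Y^{dn}$ (\cite{Il}, Th\'eor\`eme~4.4). The
geometric generic fibre of $\Gcal'$ is isomorphic to $X$. By the
Serre-Tate theorem and Grothendieck's existence theorem,
$\Gcal'\times\Gcal'^t$ comes from a deformation of the polarized
abelian variety $B_0^{dn}$ over $k[\![u]\!]$. Its generic point lies in
$\Ccal(X)$, which proves (1).

Assume (1). Then $\Acal_g$ has a $k[\![t]\!]$-valued point with special
point $B_0^{dn}$ and with generic point in $\Ccal(X)$. Let $\Mcal$ be
the associated Dieudonn\'e module over the perfection of $k[\![t]\!]$.
Each of its two geometric fibres has the form $M\oplus M^t$, where $M$
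belongs to $X$ or to $Y^{dn}$. Since $pM\subset V^{12}M$, the Hodge
slopes of $F^{12}$ lie in $\{0,1\}$ on $M^t$ and in $\{11,12\}$ on $M$.
Hence in both fibres the point $(g,12\dim X)$ is a break point of the
Newton polygon of $F^{12}$ and lies on its Hodge polygon.

Under exactly these hypotheses, Katz's theorem on the Newton-Hodge
filtration (\cite{Ka}, Theorem~2.4.2) provides a direct summand
$\Mcal_1\subset\Mcal$ of rank $g$ whose fibres are the parts with the
$g$ smallest Newton slopes. These are the modules $M^t$. The summand
$\Mcal_1$ is stable under $F$ and $V$, because its generic fibre is.
The Dieudonn\'e module $\Mcal/\Mcal_1$ shows that $X$ specializes to
$Y^{dn}$. Now \eqref{main} gives (2).
\end{proof}

%--------------------------------------------------------------------

\begin{thebibliography}{PWZ}

\bibitem[Be]{Be} P.~Berthelot, \emph{Th\'eorie de Dieudonn\'e sur un
anneau de valuation parfait}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13}
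(1980).

\bibitem[BW]{BW} M.~R. Bridson, H.~Wilton, \emph{The triviality problem
for profinite completions}, Invent. Math. \textbf{202} (2015).

\bibitem[Ha]{Ha} S.~Harashita, \emph{Configuration of the central
streams in the moduli of abelian varieties}, Asian J. Math. \textbf{13}
(2009).

\bibitem[HH]{HH} N.~Higuchi, S.~Harashita, \emph{On specializations of
minimal $p$-divisible groups}, Yokohama Math. J. \textbf{64} (2018).

\bibitem[Il]{Il} L.~Illusie, \emph{D\'eformations de groupes de
Barsotti-Tate (d'apr\`es A.~Grothendieck)}, Ast\'erisque \textbf{127}
(1985).

\bibitem[Ka]{Ka} N.~M. Katz, \emph{Slope filtration of $F$-crystals},
Ast\'erisque \textbf{63} (1979).

\bibitem[KL]{KL} J.-S. Koskivirta, L.~La Porta, \emph{Decidability of
singularities in the Ekedahl-Oort stratification}, arXiv:2603.17604.

\bibitem[KY]{KY} L.~K\"uhne, G.~Yashfe, \emph{Representability of
matroids by $c$-arrangements is undecidable}, Israel J. Math.
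\textbf{252} (2022).

\bibitem[La]{La} E.~Lau, \emph{Smoothness of the truncated display
functor}, J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem[MW]{MW} B.~Moonen, T.~Wedhorn, \emph{Discrete invariants of
varieties in positive characteristic}, Int. Math. Res. Not. (2004),
no.~72.

\bibitem[Oo1]{Oo1} F.~Oort, \emph{Newton polygons and formal groups:
conjectures by Manin and Grothendieck}, Ann. of Math. \textbf{152}
(2000).

\bibitem[Oo2]{Oo2} F.~Oort, \emph{Foliations in moduli spaces of
abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[PWZ]{PWZ} R.~Pink, T.~Wedhorn, P.~Ziegler, \emph{Algebraic zip
data}, Doc. Math. \textbf{16} (2011).

\bibitem[Re]{Re} M.~Reineke, \emph{Every projective variety is a quiver
Grassmannian}, Algebr. Represent. Theory \textbf{16} (2013).

\bibitem[Sl]{Sl} A.~M. Slobodskoi, \emph{Undecidability of the
universal theory of finite groups}, Algebra i Logika \textbf{20}
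(1981).

\bibitem[Sm]{Sm} S.~O. Smal\o, \emph{Degenerations of representations
of associative algebras}, Milan J. Math. \textbf{76} (2008).

\bibitem[Va]{Va} A.~Vasiu, \emph{Level $m$ stratifications of versal
deformations of $p$-divisible groups}, J. Algebraic Geom. \textbf{17}
(2008).

\bibitem[Vi]{Vi} E.~Viehmann, \emph{Truncations of level 1 of elements
in the loop group of a reductive group}, Ann. of Math. \textbf{179}
(2014).

\bibitem[Wd]{Wd} T.~Wedhorn, \emph{Specialization of $F$-zips}, arXiv
preprint, July 2005.

\end{thebibliography}

\end{document}
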